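\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\ve{\varepsilon}

\begin{document}

\title[Isaacs equations in a moving frame]
{Isaacs equations with measurable coefficients are well posed in almost every moving frame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic Isaacs equations whose coefficients are bounded Borel functions of $x+w_t$, where $w$ is a continuous path. We prove that for almost every $w$, in the sense of prevalence, all such equations, degenerate or not, satisfy the comparison principle. The Cauchy problem then has a unique solution, which is stable under weak convergence of the operators. For uniformly parabolic equations one can take as $w$ a fractional Brownian motion with Hurst index below an explicit constant depending only on the dimension. For $w=0$ uniqueness is known to fail even for linear equations.
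\end{abstract}

\maketitle

\section{Introduction}

We study uniqueness for parabolic Isaacs equations whose coefficients have no regularity in the space variables. We show that almost every continuous motion of the medium restores uniqueness for all such equations at once.

Let $\bS$ be the space of symmetric $d\times d$ matrices with the operator norm, and let $A$ and $B$ be countable sets. For $\alpha\in A$ and $\beta\in B$ take bounded Borel functions $a^{\alpha\beta}$, $b^{\alpha\beta}$, $f^{\alpha\beta}$ on $\bR^d$ with values in $\bS$, $\bR^d$, $\bR$, respectively, such that $a^{\alpha\beta}\ge0$. Put
\begin{equation}\label{F}
F(M,p,y)=\sup_{\alpha\in A}\inf_{\beta\in B}
\big[\tr(a^{\alpha\beta}(y)M)+b^{\alpha\beta}(y)\cdot p+f^{\alpha\beta}(y)\big].
\end{equation}
Fix $T\in(0,\infty)$ and a path $w\in\cC:=C([0,T+1],\bR^d)$. Our object is the equation
\begin{equation}\label{eq}
\partial_tu+F(D^2u,Du,x+w_t)=0\quad\text{in }[0,T)\times\bR^d
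\end{equation}
with terminal condition $u(T,\cdot)=g$. For $w=0$ this is the usual Isaacs equation. In general $v(t,y)=u(t,y-w_t)$ formally satisfies
$$
dv+F(D^2v,Dv,y)\,dt+Dv\cdot dw_t=0,
$$
an equation with transport noise of the kind introduced by Lions and Souganidis \cite{LS} (1998).

When $w=0$, uniqueness theorems ask for a definite amount of regularity. Ishii and Lions \cite{IL} (1990) treated uniformly elliptic equations with $a^{\alpha\beta}\in C^\gamma$, $\gamma>1/2$. For uniformly parabolic equations Krylov \cite{Kr14} (2014) lowered $\gamma$ to a number below $1/2$ that depends on the ellipticity constant, and in \cite{Kr17} he allowed measurable lower order terms. For degenerate equations the standard condition is that the square roots of $a^{\alpha\beta}$ be Lipschitz continuous, see \cite{CIL}.

If the leading coefficients are uniformly nondegenerate but only measurable, $L_p$-viscosity solutions exist by Crandall, Kocan, and \'Swi\c{e}ch \cite{CKS} (2000). However, Nadirashvili \cite{Na} (1997) and Safonov \cite{Sa} (1999) showed that for $d\ge3$ uniqueness fails already for linear equations: smooth approximations of the same coefficients may lead to different limits. Le, Sun, and Tran \cite{LST} (2026) found that such limits need not even have bounded variation.

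That an irregular path can restore uniqueness is well known for ordinary differential equations (Davie \cite{Da}), linear transport equations (Flandoli, Gubinelli, and Priola \cite{FGP}), and scalar conservation laws (Gess and Maurelli \cite{GM}). We borrow from Catellier and Gubinelli \cite{CG} and Harang and Perkowski \cite{HP} the idea of averaging along a path with smooth occupation densities. From Galeati and Gubinelli \cite{GG} we borrow the formulation in terms of prevalence. In those works the rough coefficient is of first order. For singular diffusion coefficients perturbed by a fractional Brownian path, Bechtold and Hofmanov\'a \cite{BH} obtained existence of weak solutions.

We prove that for almost every $w$ the Cauchy problem for \eqref{eq} is well posed for every $F$ of the form \eqref{F}. No continuity, convexity, or ellipticity is assumed, so first-order equations with Borel Hamiltonians are included. As far as we know, the result is new even for linear uniformly parabolic equations, where it removes Nadirashvili's nonuniqueness.

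The difficulty is the following. Averages of $F(M,p,x+w_t)$ over a time interval are smooth in $x$, but only if $M$ is kept fixed during that interval. The theorem on sums \cite{CIL} produces matrices $M$ at an infinitesimal scale, where no averaging has taken place. We therefore need paraboloids that touch in a cylinder of a definite size. This idea is due to Caffarelli and Souganidis \cite{CS} (2008), who used it for error estimates; see Turanova \cite{Tu} for the parabolic case. Their arguments rely on uniform ellipticity and on translation invariance in all variables. We use instead an elementary identity for $u(t,x)-v(t,y)$ at equal times.

Two limitations should be stated. We claim nothing about a medium at rest. Also, our bound on the Hurst index is very small and is presumably far from optimal, although Brownian motion is not rough enough (Remark \ref{brown}).

Section \ref{s2} contains the main results, which are derived there from Lemma \ref{lip} and Theorems \ref{est} and \ref{paths}. Section \ref{s3} provides the substitute for the theorem on sums. The three remaining statements are proved in Sections \ref{s4}, \ref{s5}, and \ref{s6}, respectively.

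\section{Main results}\label{s2}

Fix $K_0\in[1,\infty)$.

\begin{assumption}\label{A1}
For all values of the arguments, $a^{\alpha\beta}\ge0$ and $\tr a^{\alpha\beta},|b^{\alpha\beta}|,|f^{\alpha\beta}|\le K_0$.
\end{assumption}

Set $F_0(M,p,t,x)=F(M,p,x+w_t)$ and, for $\tau\in(0,1]$,
$$
F_\tau(M,p,t,x)=\frac1\tau\int_t^{t+\tau}F(M,p,x+w_s)\,ds .
$$
Writing $F_\tau[u](t,x)=F_\tau(D^2u,Du,t,x)$, we embed \eqref{eq} in the family
\begin{equation}\label{eqt}
\partial_tu+F_\tau[u]=0,\qquad\tau\in[0,1].
\end{equation}

A \emph{cylinder} is a set $C=(t_1,t_2)\times G$, where $0\le t_1<t_2\le T$ and $G$ is an open ball. We put $\partial'C=\partial C\setminus(\{t_1\}\times G)$. A \emph{test function} on $C$ is a function $\phi$, Lipschitz continuous in $t$ uniformly in $x$, such that $\phi,D\phi,D^2\phi\in C(\bar C)$.

\begin{definition}\label{def}
A bounded continuous function $u$ on $[0,T]\times\bR^d$ is a \emph{subsolution} of \eqref{eqt} if
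$$
\max_{\bar C}(u-\phi)=\max_{\partial'C}(u-\phi)
$$
whenever $\phi$ is a test function on a cylinder $C$ and $\partial_t\phi+F_\tau[\phi]\le0$ a.e.\ in $C$. \emph{Supersolutions} are defined symmetrically, and a \emph{solution} is both.
\end{definition}

Every bounded continuous $L_p$-viscosity subsolution in the sense of \cite{CKS} has this property: add $\kappa/(t-t_1)$ to $\phi$ and let $\kappa\downarrow0$. So our uniqueness statements cover $L_p$-viscosity solutions.

Following \cite{HSY}, we say that a property holds for \emph{almost every} $w\in\cC$ if it holds on a Borel set $\mathcal G$ for which there is a compactly supported probability measure $P$ on $\cC$ with $P(\mathcal G-\varphi)=1$ for all $\varphi\in\cC$. Such sets are dense in $\cC$. By $C^2_b$ we denote the space of functions that are bounded and continuous together with their first and second derivatives.

\begin{theorem}\label{main}
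For almost every $w\in\cC$ the following holds for all $K_0$, all $F$ satisfying Assumption \ref{A1}, and all bounded uniformly continuous $g$.

(i) If $u$ is a subsolution and $v$ is a supersolution of \eqref{eq} and $u(T,\cdot)\le g\le v(T,\cdot)$, then $u\le v$.

(ii) Equation \eqref{eq} has a unique solution $u$ with $u(T,\cdot)=g$.

(iii) Let $F^{(j)}$ satisfy Assumption \ref{A1} with the same $K_0$, and let $F^{(j)}(M,p,\cdot)\to F(M,p,\cdot)$ weakly$^*$ in $L_\infty$ for every $(M,p)$. Then the corresponding solutions converge to $u$ locally uniformly.

(iv) If $g\in C^2_b$, then $u$ is H\"older continuous in $x$ with any exponent less than one, uniformly in $t$.
\end{theorem}

For nondegenerate equations much less is needed. Call $w$ \emph{$\rho$-irregular} if for a constant $K$, all $s,t\in[0,T+1]$, and all $\xi\in\bR^d$,
\begin{equation}\label{irr}
\Big|\int_s^te^{i\xi\cdot w_r}\,dr\Big|\le K|t-s|^{1/2}(1+|\xi|)^{-\rho}.
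\end{equation}
By Theorem 1.4 of \cite{CG}, a fractional Brownian motion with Hurst index $H$ is almost surely $\rho$-irregular for every $\rho<1/(2H)$.

\begin{theorem}\label{fbm}
Let $w$ be $\rho$-irregular with $\rho>15(d+1)^2(d+2)$. Then, for any $\delta>0$, assertions (i)--(iii) of Theorem \ref{main} hold in the class of operators with $a^{\alpha\beta}\ge\delta I$. In particular, they hold almost surely, for all $\delta$, $K_0$, and $F$ at once, if $w$ is a fractional Brownian motion with
$$
H<\frac1{30(d+1)^2(d+2)}.
$$
\end{theorem}

Both theorems follow from one estimate. Let $\ell_{t,\tau}$ be the density of the normalized occupation measure of $w$ on $[t,t+\tau]$, so that
$$
\frac1\tau\int_t^{t+\tau}h(w_s)\,ds=\int_{\bR^d}h(y)\ell_{t,\tau}(y)\,dy
$$
for bounded Borel $h$. Put
$$
\Lambda(\tau)=1+\sup\{|D^2\ell_{t,\tau}(y)|:\ 0\le t\le T+1-\tau,\ y\in\bR^d\},
$$
with $\Lambda(\tau)=\infty$ unless all these densities exist and are of class $C^2$.

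\begin{assumption}\label{A2}
For a constant $K_1$ we have $|w|\le K_1$ and $\Lambda(\tau)\le K_1\tau^{-1/2}$ for all $\tau\in(0,1]$.
\end{assumption}

In the next two statements Assumptions \ref{A1} and \ref{A2} are in force and $g\in C^2_b$. The letter $N$ stands for constants depending only on $d$, $T$, $K_0$, $K_1$, and $\|g\|_{C^2_b}$.

\begin{lemma}\label{lip}
For $\tau\in(0,1]$ equation \eqref{eqt} has a unique bounded continuous viscosity solution $U_\tau$ with $U_\tau(T,\cdot)=g$. It is a solution in the sense of Definition \ref{def}, $|U_\tau-g|\le N(T-t)$, and
\begin{equation}\label{L}
|U_\tau(t,x)-U_\tau(s,y)|\le L(\tau)\big(|x-y|+|t-s|^{1/2}\big),
\end{equation}
where $1\le L(\tau)\le Ne^{N\Lambda(\tau)}$. If $a^{\alpha\beta}\ge\delta I$ with $\delta>0$, one can take $L(\tau)=N\Lambda(\tau)$ with $N$ depending also on $\delta$.
\end{lemma}

\begin{theorem}\label{est}
Let $n=10(d+1)^2$, $\tau\in(0,1]$, and $\tau'\in[0,\tau]$. Let $u$ be a subsolution of $\partial_tu+F_{\tau'}[u]=0$ with $u(T,\cdot)\le g$. Then
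$$
u\le U_\tau+N\omega(\tau),\qquad\text{where}\quad \omega(\tau)=\Lambda(\tau)L^2(\tau)\tau^{1/n}.
$$
Likewise, a supersolution $v$ with $v(T,\cdot)\ge g$ satisfies $v\ge U_\tau-N\omega(\tau)$.
\end{theorem}

\begin{theorem}\label{paths}
For almost every $w\in\cC$ there is a constant $K$ such that $\Lambda(\tau)\le K[\ln(e/\tau)]^{(d+2)/(d+3)}$ for all $\tau\in(0,1]$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fbm}]
For the paths of Theorem \ref{paths}, Assumption \ref{A2} holds and $\Lambda L^2=\tau^{-o(1)}$ as $\tau\downarrow0$. Under the conditions of Theorem \ref{fbm}, Fourier inversion gives
$$
\Lambda(\tau)\le1+\int_{\bR^d}|\xi|^2\min\big(1,K\tau^{-1/2}|\xi|^{-\rho}\big)\,d\xi\le N\tau^{-(d+2)/(2\rho)}.
$$
Then Assumption \ref{A2} holds again, and $\omega\le N\Lambda^3\tau^{1/n}$ with $3(d+2)/(2\rho)<1/n$. In both cases $\omega(\tau)\to0$ as $\tau\downarrow0$.

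To prove (i), take $g'\in C^2_b$ with $|g-g'|\le\kappa$ and apply Theorem \ref{est} to $u-\kappa$, $v+\kappa$, and $g'$. Letting $\tau\downarrow0$ we get $u\le v+2\kappa$, and $\kappa>0$ is arbitrary.

By (i), solutions depend continuously on $g$ in the uniform norm, and uniform limits of solutions are solutions. So in the rest of the proof we may assume that $g\in C^2_b$. Theorem \ref{est} with $u=U_{\tau'}$ shows that $U_\tau$ converges uniformly to a function $u$ as $\tau\downarrow0$. Let $\phi$ be a test function on $(t_1,t_2)\times G$ with $\partial_t\phi+F_0[\phi]\le0$ a.e., and put
\begin{equation}\label{av}
\phi^\tau(t,x)=\frac1\tau\int_t^{t+\tau}\phi(s,x)\,ds,\qquad t_1\le t\le t_2-\tau.
\end{equation}
Average the inequality in time and use the uniform continuity of $D\phi$ and $D^2\phi$. This gives $\partial_t\phi^\tau+F_\tau[\phi^\tau]\le\kappa_\tau$ a.e., with constants $\kappa_\tau\to0$. Test $U_\tau$ with $\phi^\tau+\kappa_\tau(t_2-t)$ and pass to the limit. We see that $u$ is a subsolution. In the same way it is a supersolution, and (ii) follows.

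In (iii), for fixed $\tau>0$ we have $F^{(j)}_\tau\to F_\tau$ locally uniformly, because $F^{(j)}_\tau$ is the convolution of $F^{(j)}$ with a fixed $C^2$ kernel. By \eqref{L} and the stability and uniqueness of viscosity solutions, $U^{(j)}_\tau\to U_\tau$ locally uniformly. It remains to note that the estimate of Theorem \ref{est} is uniform in $j$.

Finally, $|u(t,x)-u(t,y)|\le N\omega(\tau)+L(\tau)|x-y|$, and the choice $\tau=|x-y|^n$ for $|x-y|\le1$ yields (iv).
\end{proof}

\begin{corollary}
Let $w$ be as in Theorem \ref{main} or \ref{fbm}, and let $\sigma$ and $b$ be bounded Borel functions with $\sigma\sigma^*\ge\delta I$, $\delta>0$. Then, for any starting point, the solution of
$$
dy_t=\sigma(y_t)\,d\mathsf W_t+b(y_t)\,dt+dw_t,\qquad t\le T,
$$
where $\mathsf W$ is a Wiener process, is unique in law.
\end{corollary}

\begin{proof}
The process $x_t=y_t-w_t$ solves a uniformly nondegenerate martingale problem. By Krylov's selection theorem (\cite{Kr73}, see also Chapter 12 of \cite{SV}), it suffices to show that any two strong Markov families of solutions coincide. For such a family and $T'\le T$, the function $E_{t,x}g(x_{T'})$ is continuous by the Krylov--Safonov theorem \cite{KS}. By the It\^o--Krylov formula it solves the corresponding linear equation \eqref{eq} up to time $T'$ in the sense of Definition \ref{def}. The conditions on $w$ used above persist if $T$ is decreased, so this function does not depend on the family.
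\end{proof}

\begin{remark}\label{brown}
Brownian paths do not suffice if $d\ge3$. Let $a^{(j)}\ge I$ be smooth, uniformly bounded, and convergent a.e. Solve \eqref{eq} with $F=\tr[(a^{(j)}(y)-I/2)M]$, a Brownian path $w$, and terminal data $g(x+w_T)$. The expectation of the solution at $t=0$ is the value at time $T$ of the semigroup with generator $\tr(a^{(j)}D^2)$ applied to $g$. If (iii) held almost surely for every $T$, these semigroups would converge for every such sequence. The examples in \cite{Na} and \cite{Sa} exclude this.
\end{remark}

\section{An auxiliary result}\label{s3}

No equation appears in this section, and $N$ and $c$ denote positive constants depending only on $d$. Let $u$ and $v$ be continuous functions on $[0,T]\times\bR^d$ such that
\begin{equation}\label{hyp}
\begin{aligned}
&u+|x|^2/2\ \text{ and }\ -v+|x|^2/2\quad\text{are convex in }x,\\
&u+t\ \text{ and }\ -v+t\quad\text{are nondecreasing in }t.
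\end{aligned}
\end{equation}
Introduce
$$
W(t,m,z)=u(t,m+z)-v(t,m-z).
$$
Then $W+|m|^2+|z|^2$ is convex in $(m,z)$ and $W+2t$ is nondecreasing in $t$. The only other property of $W$ that we need is the identity
\begin{equation}\label{swap}
W(t,m,z+\zeta)+W(t,m,z-\zeta)=W(t,m+\zeta,z)+W(t,m-\zeta,z).
\end{equation}

Call a polynomial $q(m,z)$ of degree at most two an \emph{$(r,\lambda)$-majorant at} $(t_0,m_0,z_0)$ if $t_0+r^2\le T$ and
$$
W(t,m,z)\le q(m,z)-\lambda(t-t_0)
$$
in the \emph{box} $\{t_0\le t\le t_0+r^2,\ |m-m_0|\le r,\ |z-z_0|\le r\}$, with equality at $(t_0,m_0,z_0)$. Subscripts of $q$ denote derivatives. Semiconvexity of $W$ implies $D^2q\ge-2I$. Hence
\begin{equation}\label{D2q}
|D^2q|\le N\quad\text{whenever}\quad q_{mm},\,q_{zz}\le(d+2)I.
\end{equation}

\begin{theorem}\label{sums}
Let $\eta\in(0,1]$ and $\lambda\ge d\eta$. Let $q$ be an $(r,\lambda)$-majorant at $(t_0,m_0,z_0)$ with $q_{mm}=\eta I$ and $q_{zz}=I$. Then there is a $(c\eta^{d(d+2)}r,\lambda-d\eta)$-majorant $\tilde q$ at a point $(t_1,m_1,z_1)$, with box contained in the original box, such that
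$$
\tilde q_{mm}=(d+1)\eta I,\quad\tilde q_{zz}=(d+2)\eta I,\quad
|\tilde q_m(m_1,z_1)-q_m(m_0,z_0)|\le Nr.
$$
\end{theorem}

The theorem follows by applying the next lemma with $k=1,\dots,d$ in turn. Before the $k$th application we have $\mu=k\eta$, $\nu_i=(k+1)\eta$ for $i<k$, and $\nu_i=1+(k-1)\eta$ for $i\ge k$.

\begin{lemma}\label{step}
Let $\eta\in(0,1]$, $\lambda\ge\eta$, and $k\in\{1,\dots,d\}$. Let $q$ be an $(r,\lambda)$-majorant at $(t_0,m_0,z_0)$ with
$$
q_{mm}=\mu I,\quad q_{zz}=\operatorname{diag}(\nu_i),\quad 0\le\mu\le\nu_i\le d+2.
$$
Then there is a $(c\eta^{d+2}r,\lambda-\eta)$-majorant $\tilde q$ at a point $(t_1,m_1,z_1)$, with box contained in the original box, such that
$$
\tilde q_{mm}=(\mu+\eta)I,\quad\tilde q_{zz}=\operatorname{diag}(\tilde\nu_i),\quad
\tilde\nu_k=\mu+2\eta,\quad\tilde\nu_i=\nu_i+\eta\ \ (i\ne k),
$$
and $|\tilde q_m(m_1,z_1)-q_m(m_0,z_0)|\le Nr$.
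\end{lemma}

\begin{proof}
Translate $(t_0,m_0,z_0)$ to the origin. Write $z=(s,z')$, where $s$ is the $k$th coordinate, and put $\gamma=1/16$ and
$$
\Gamma=W-q+(\lambda-\eta)t-\tfrac\eta2(|m|^2+|z'|^2).
$$
The function $\Gamma+2t$ is nondecreasing in $t$, and $\Gamma$ is semiconvex in $(m,z)$ with constant $N$. For $|\xi|\le\gamma\eta r$ we have in the box
\begin{equation}\label{up}
\Gamma+\xi\cdot m\le-\eta t-\tfrac\eta4(|m|^2+|z'|^2)+\gamma^2\eta r^2.
\end{equation}
The function $s\mapsto\Gamma(0,0,s,0)$ is semiconvex and attains its maximum, which is zero, at $s=0$. Hence there is $\sigma=c\sqrt\eta\,r\le\gamma r$ such that
\begin{equation}\label{low}
\Gamma(0,0,s,0)\ge-\gamma^2\eta r^2\quad\text{for }|s|\le\sigma.
\end{equation}

\emph{Step 1. Contact sets.} For $|s|\le\sigma$ and $|\xi|\le\gamma\eta r$ let
$$
G(t;s,\xi)=\max\{\Gamma(t',m,s,z')+\xi\cdot m:\ t\le t'\le r^2,\ |m|\le r,\ |z'|\le r/2\}.
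$$
Fix $s$ and consider the points $(t,m,z',\xi)$ in these ranges for which
\begin{equation}\label{cont}
\Gamma(t,m,s,z')+\xi\cdot m=G(t;s,\xi)\ge-2\gamma^2\eta r^2.
\end{equation}
They form a compact set, on which $|m|,|z'|\le r/4$ by \eqref{up}. Denote by $Z_s$ and $E_s$ its projections on the variables $(t,m)$ and $(t,\xi)$, respectively. We claim that
\begin{equation}\label{meas}
|Z_s|\ge c\eta^{d+1}r^{d+2}.
\end{equation}

The function $G$ is nonincreasing and $2$-Lipschitz in $t$. By \eqref{low} and \eqref{up} it is at least $-\gamma^2\eta r^2$ at $t=0$ and less than $-2\gamma^2\eta r^2$ at $t=r^2$. So, for each $\xi$, the times at which $G\ge-2\gamma^2\eta r^2$ and $\partial_tG<0$ form a set of measure at least $\gamma^2\eta r^2/2$. At such a time the maximum defining $G$ is attained with $t'=t$. It follows that $|E_s|\ge c\eta r^2(\eta r)^d$.

Now fix $t$ and argue as in Jensen's lemma \cite{Je}. The function $\Phi(m)=\max_{|z'|\le r/2}\Gamma(t,m,s,z')$ is semiconvex with constant $N$. Suppose that \eqref{cont} holds for $(m,\xi)$ and for $(\hat m,\hat\xi)$, with some values of $z'$. Then $\Phi$ is differentiable at $m$ and $\hat m$ with gradients $-\xi$ and $-\hat\xi$. For $|e|=|m-\hat m|$ semiconvexity gives
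$$
\Phi(\hat m+e)\ge\Phi(m)-\xi\cdot(\hat m-m)-\hat\xi\cdot e-N|e|^2,
$$
while maximality at $m$ gives $\Phi(\hat m+e)\le\Phi(m)-\xi\cdot(\hat m+e-m)$. Hence $|\xi-\hat\xi|\le N|m-\hat m|$. Thus each time section of $E_s$ is a Lipschitz image of the same section of $Z_s$, and \eqref{meas} follows.

\emph{Step 2. The new polynomial.} All the sets $Z_s$ lie in $[0,r^2]\times\{|m|\le r\}$. By \eqref{meas}, among $N\eta^{-d-1}$ equally spaced values of $s$ in $[-\sigma,\sigma]$ there are two, $s_-<s_+$, whose sets have a common point $(t^*,m^*)$. We have
$$
s_+-s_-\ge c\eta^{d+3/2}r.
$$
Let $\xi_\pm$ and $z'_\pm$ be the corresponding values in \eqref{cont}. Let $\xi(s)$ and $G(s)$ be the affine functions of $s$ that equal $\xi_\pm$ and $G(t^*;s_\pm,\xi_\pm)$ at $s_\pm$. Put
$$
\tilde\Gamma=\Gamma+\xi(s)\cdot m-G(s)+\tfrac12(\nu_k-\mu-2\eta)(s-s_-)(s-s_+).
$$
Then $\tilde\Gamma=W-\tilde q+(\lambda-\eta)t$, where $\tilde q$ is a quadratic polynomial whose blocks $\tilde q_{mm}$ and $\tilde q_{zz}$ are as in the statement. Consider $\tilde\Gamma$ on
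$$
\mathcal D=\{t^*\le t\le r^2,\ |m|\le r,\ s_-\le s\le s_+,\ |z'|\le r/2\}.
$$
On the faces $s=s_\pm$ we have $\tilde\Gamma\le0$, with equality at $(t^*,m^*,z_\pm)$, where $z_\pm=(s_\pm,z'_\pm)$. Write $z_\pm=\bar z\pm\zeta$. The points $(t^*,m^*\pm\zeta,\bar z)$ belong to $\mathcal D$. By \eqref{swap} and the inequalities $\nu_i\ge\mu$,
$$
\tilde\Gamma(t^*,m^*+\zeta,\bar z)+\tilde\Gamma(t^*,m^*-\zeta,\bar z)
=(\tilde q_{zz}-\tilde q_{mm})\zeta\cdot\zeta\ge\tfrac\eta4(s_+-s_-)^2.
$$
So the maximum of $\tilde\Gamma$ over $\mathcal D$ is at least $\eta(s_+-s_-)^2/8$. Let it be attained at $(t_1,m_1,z_1)$, where $z_1=(s_1,z_1')$.

\emph{Step 3. The new box.} Clearly $s_-<s_1<s_+$. Semiconvexity in $s$ at this interior maximum yields
$$
0\ge\tilde\Gamma(t_1,m_1,s_\pm,z_1')\ge\tfrac\eta8(s_+-s_-)^2-N(s_1-s_\pm)^2.
$$
Therefore $|s_1-s_\pm|\ge c\eta^{d+2}r$. Next, the last term in the definition of $\tilde\Gamma$ is at most $\eta\sigma^2$ on $\mathcal D$. So \eqref{up} and \eqref{cont} imply
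$$
t_1+\tfrac14(|m_1|^2+|z_1'|^2)\le4\gamma^2r^2.
$$
Consequently, the box of size $c\eta^{d+2}r$ at $(t_1,m_1,z_1)$ lies in $\mathcal D$, and $\tilde q$ plus a constant is the required majorant. Finally, $\tilde q_m=q_m+\eta m-\xi(s)$, and the last assertion follows from \eqref{D2q}.
\end{proof}

\section{Proof of Lemma \ref{lip}}\label{s4}

From now on $N$ has the same meaning as in Lemma \ref{lip}. We begin with properties of $F_\tau$ that will also be used in Section \ref{s5}. The order of $\sup$ and $\inf$ plays no role in either section.

For all $\tau\in[0,1]$ we have $|F_\tau|\le K_0(|M|+|p|+1)$, and $F_\tau$ is $K_0$-Lipschitz in $M$ and in $p$. Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\psi=\langle x\rangle+3K_0(T-t)$. Test with $g+N(T-t)+\kappa\psi$ on large cylinders and let $\kappa\downarrow0$. We find that any subsolution of \eqref{eqt} with $u(T,\cdot)\le g$ satisfies
\begin{equation}\label{bar}
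u\le g+N(T-t).
\end{equation}

The densities $\ell_{t,\tau}$ vanish for $|y|>K_1$. So the $L_1$-norms of $D\ell_{t,\tau}$ and $D^2\ell_{t,\tau}$ are at most $N\Lambda(\tau)$. By Assumption \ref{A2}, for $\tau\in[0,1]$ and $0\le t_2-t\le1$ the function
$$
\chi(t,x)=\int_t^{t_2}F_\tau(M,p,s,x)\,ds
$$
therefore satisfies
\begin{equation}\label{corr}
|D\chi|+|D^2\chi|\le N(t_2-t)^{1/2}(|M|+|p|+1).
\end{equation}
For $\tau>0$ this follows from the case $\tau=0$ by averaging over time shifts. The same bound for increments in $t$ shows that $\chi$ is a test function.

\begin{lemma}\label{struct}
Let $\tau\in(0,1]$ and $a^{\alpha\beta}\ge\delta I$ with $\delta\ge0$. Let $X,Y\in\bS$ and $K,\eta\ge0$ be such that
\begin{equation}\label{XY}
s^2X-\hat s^2Y\le[K(s-\hat s)^2+\eta\hat s^2]I\quad\text{for all }s,\hat s\ge0.
\end{equation}
Then
\begin{multline*}
F_\tau(X,p,t,x)-F_\tau(Y,p,t,y)\le\delta\tr(X-Y)+K_0\eta\\
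+N\Lambda(\tau)\big[K|x-y|^2+(1+|p|)|x-y|\big].
\end{multline*}
\end{lemma}

\begin{proof}
Subtracting $\delta\tr M$ from $F$, we may assume that $\delta=0$. With $\ell=\ell_{t,\tau}$ we have
$$
F_\tau(M,p,t,x)=\int_{\bR^d}F(M,p,\xi)\ell(\xi-x)\,d\xi.
$$
Take $s^2=\ell(\xi-x)$ and $\hat s^2=\ell(\xi-y)$. By \eqref{F} and \eqref{XY},
$$
s^2F(X,p,\xi)-\hat s^2F(Y,p,\xi)\le K_0\big[K(s-\hat s)^2+\eta\hat s^2+(1+|p|)|s^2-\hat s^2|\big].
$$
Since $\ell\ge0$, we have $|D\ell|^2\le2\Lambda(\tau)\ell$, so that $(s-\hat s)^2\le\Lambda(\tau)|x-y|^2$. It remains to integrate in $\xi$ over the supports of $s$ and $\hat s$.
\end{proof}

Now fix $\tau\in(0,1]$ and write $\Lambda=\Lambda(\tau)$. The operator $F_\tau$ is continuous, and by Lemma \ref{struct} it satisfies the structure condition (3.14) of \cite{CIL}. The standard comparison theorem and Perron's method, with barriers $g\pm N(T-t)$, give a unique bounded continuous viscosity solution $U=U_\tau$. A test function can be made continuously differentiable in $t$ by the averaging \eqref{av} over a short interval. Hence $U$ is a solution in the sense of Definition \ref{def}.

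For the Lipschitz estimate we use the method of Ishii and Lions \cite{IL}. Suppose that for some $\kappa>0$ the function
\begin{equation}\label{dbl}
U(t,x)-U(t,y)-J(t)\varphi(|x-y|)-\kappa\psi(t,x)-\kappa/t
\end{equation}
has a positive maximum at a point with $0<t<T$ and $r:=|x-y|>0$. Here $J\ge1$, $0\le\varphi'\le1$, and $\varphi''\le0$.

The parabolic theorem on sums (Theorem 8.3 of \cite{CIL}) provides $X,Y\in\bS$ with $s^2X-\hat s^2Y\le(s-\hat s)^2Z$ for all real $s,\hat s$. The matrix $Z$ can be taken as close as we wish to the Hessian of $J\varphi(|\cdot|)$ at $x-y$. Thus \eqref{XY} holds with $K=2J/r$ and $\eta=0$. Taking $s=\pm\hat s$ we also get $\tr(X-Y)\le2J\varphi''(r)$. The function $U-\kappa\psi-\kappa/t$ is a strict subsolution, and so Lemma \ref{struct} yields
\begin{equation}\label{ineq}
-J'(t)\varphi(r)<2\delta J\varphi''(r)+N\Lambda Jr.
\end{equation}

In the general case take $\varphi(r)=r$ and $J=N_1e^{N_1\Lambda(T-t)}$. For large $N_1$ the function \eqref{dbl} is negative at $t=T$, and \eqref{ineq} is impossible.

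If $\delta>0$, restrict \eqref{dbl} to $|x-y|\le r_0$ and take $\varphi(r)=r-r^{3/2}/3$. Choose $r_0=1/(N_1\Lambda)\le1$ with $N_1$ so large that the right-hand side of \eqref{ineq} is negative for $r\le r_0$. Then take the constant $J=N/r_0$ so large that \eqref{dbl} is negative for $t=T$ and for $|x-y|=r_0$. Again \eqref{ineq} is impossible.

In both cases \eqref{dbl} is nonpositive for all $\kappa>0$, and $U$ is Lipschitz in $x$ with constant $J_0=J(0)$. For $t<s$ and $h=(s-t)^{1/2}$, compare $U$ on $[t,s]$ with the functions
$$
(t',y)\mapsto U(s,x)\pm J_0\big[(|y-x|^2+h^2)^{1/2}+Nh^{-1}(s-t')\big].
$$
This gives $|U(t,x)-U(s,x)|\le NJ_0h$ and completes the proof of Lemma \ref{lip}.\qed

\section{Proof of Theorem \ref{est}}\label{s5}

By symmetry it suffices to treat subsolutions. Write $U$, $\Lambda$, $L$ for $U_\tau$, $\Lambda(\tau)$, $L(\tau)$, and put $\ve=\tau^{1/n}$. By \eqref{bar} we have $u-U\le N$. So we may assume that $\ve$ is as small as needed and that $\Lambda L^2\ve\le1$. In particular, $L\le\ve^{-1/2}$.

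\emph{Step 1. Regularization.} Let $K=4K_0/\ve$ and
\begin{align*}
\bar u(t,x)&=\sup\{u(t',x')-|x-x'|^2/(2\ve)-K(t-t'):\ 0\le t'\le t,\ x'\in\bR^d\},\\
\bar v(t,y)&=\inf\{U(t',y')+|y-y'|^2/(2\ve)+K(t-t'):\ 0\le t'\le t,\ y'\in\bR^d\}.
\end{align*}
These functions are bounded and continuous, $\bar u\ge u$, $\bar v\le U$, and $\bar v$ is $L$-Lipschitz in $y$. The pair $\bar u/K$, $\bar v/K$ satisfies \eqref{hyp}. By \eqref{bar} and Lemma \ref{lip},
\begin{equation}\label{term}
\bar u(t,x)-\bar v(t,y)-|x-y|^2/(2\ve)\le N\ve+N(T-t).
\end{equation}

Let $\lambda=N_1\Lambda L^2\ve$, where $N_1\ge2d$ will be chosen at the end. The constants $N$, $N_2$, and $c$ below do not depend on $N_1$. For $\kappa\in(0,\ve]$ let $(t_0,x_0,y_0)$ be a maximum point of
\begin{equation}\label{Psi}
\bar u(t,x)-\bar v(t,y)-|x-y|^2/(2\ve)-\lambda(T-t)-\kappa\langle(x+y)/2\rangle.
\end{equation}
If $t_0\ge T-\ve$ for every $\kappa$, then \eqref{term} shows, as $\kappa\downarrow0$, that $u-U\le N\ve+\lambda T$. This is the desired estimate. We therefore assume that $t_0<T-\ve$ and look for a contradiction. Note that $|x_0-y_0|\le2L\ve$, since $\bar v$ is $L$-Lipschitz.

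\emph{Step 2. Touching in a cylinder.} Put $m=(x+y)/2$ and $z=(x-y)/2$. The maximality in \eqref{Psi} provides an $(\ve^2,\lambda/K)$-majorant for the pair $\bar u/K$, $\bar v/K$. We may take it with $q_{mm}=\eta I$, where $\eta=\ve/K$, with $q_{zz}=I$, and with $|q_m|\le\eta$ at the point of contact.

Apply Theorem \ref{sums} and multiply the result by $K$. We obtain a point $(t_1,x_1,y_1)$ with $|x_1-y_1|\le NL\ve$, a radius
$$
r=c\,\ve^{2(d+1)^2}\le\ve^2,
$$
and a quadratic polynomial $q(x,y)$ such that
\begin{equation}\label{touch}
\bar u(t,x)-\bar v(t,y)\le q(x,y)-\tfrac\lambda2(t-t_1)
\end{equation}
for $0\le t-t_1\le r^2$ and $|x-x_1|,|y-y_1|\le r$, with equality at $(t_1,x_1,y_1)$.

Denote $X'=q_{xx}$, $Y=-q_{yy}$, $p=q_x(x_1,y_1)$, and $p'=-q_y(x_1,y_1)$. Since $q_{xx}+q_{yy}=(q_{mm}+q_{zz})/2$ and $q_x+q_y=q_m$, we have
\begin{equation}\label{props}
X'\le Y+(d+2)\ve I,\quad|p-p'|\le N\ve,\quad|p'|\le L,\quad|D^2q|\le N/\ve.
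\end{equation}
By semiconvexity $X'\ge-I/\ve$ and $Y\le I/\ve$. Hence $|X'|,|Y|\le2/\ve$.

Let $(t',x')$ and $(t'',y')$ attain the supremum in $\bar u(t_1,x_1)$ and the infimum in $\bar v(t_1,y_1)$. Then $x'-x_1=\ve p$ and $y_1-y'=\ve p'$, so that
\begin{equation}\label{dist}
|x'-y'|\le NL\ve.
\end{equation}

We claim that $t'=t''=t_1$. Suppose that $t'<t_1$. By the definition of $\bar u$ and by \eqref{touch}, for $t\le t_1$ and $|x-x'|\le r$,
$$
u(t,x)\le\phi_0(t,x):=q(x-x'+x_1,y_1)+K(t_1-t)+\text{const},
$$
with equality at $(t',x')$. On the cylinder $(t',t_1)\times\{|x-x'|<r\}$ consider $\phi=\phi_0+|x-x'|^2+t-t'$. For small $\ve$ we have $|D^2\phi|+|D\phi|+1\le3/\ve$, and hence $\partial_t\phi+F_{\tau'}[\phi]\le0$. But $u<\phi$ on the parabolic boundary and $u=\phi$ at $(t',x')$, which contradicts Definition \ref{def}. The proof for $t''$ is the same.

\emph{Step 3. Back to $u$ and $U$.} Let $S=I-\ve X'/3$, so that $|S|\le2$. For any vector $e$,
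\begin{align*}
u(t,x'+e)&\le\bar u(t,x_1+Se)+|x'-x_1+(I-S)e|^2/(2\ve),\\
U(t,y'+e)&\ge\bar v(t,y_1+e)-|y'-y_1|^2/(2\ve),
\end{align*}
with equalities at $t=t_1$, $e=0$. Combining this with \eqref{touch} we get a quadratic polynomial $Q$ such that
\begin{equation}\label{touch2}
u(t,x)-U(t,y)\le Q(x,y)-\tfrac\lambda2(t-t_1)
\end{equation}
for $0\le t-t_1\le r^2$ and $|x-x'|,|y-y'|\le r/2$, with equality at $(t_1,x',y')$. At $(x',y')$ we have $Q_x=p$ and $Q_y=-p'$. Moreover, $|D^2Q|\le N/\ve$, $Q_{yy}=-Y$, and, since $|\ve X'|\le2$,
$$
X:=Q_{xx}=SX'S+(I-S)^2/\ve\le X'-\tfrac\ve3(X')^2.
$$
Write $s^2-\hat s^2=2s(s-\hat s)-(s-\hat s)^2$ and use \eqref{props} and $X'\ge-I/\ve$. This gives
\begin{align*}
s^2X-\hat s^2Y&\le2s(s-\hat s)X'-\tfrac\ve3s^2(X')^2-(s-\hat s)^2X'+(d+2)\ve\hat s^2I\\
&\le\big[4\ve^{-1}(s-\hat s)^2+(d+2)\ve\hat s^2\big]I.
\end{align*}
By Lemma \ref{struct} with $\delta=0$, \eqref{props}, and \eqref{dist}, we conclude that for all $t$
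\begin{equation}\label{Fdiff}
F_\tau(X,p,t,x')-F_\tau(Y,p',t,y')\le N\Lambda L^2\ve.
\end{equation}

\emph{Step 4. Using the equations.} Put $\theta=\ve^4r^4$ and $t_2=t_1+\theta$. By \eqref{L},
\begin{equation}\label{time}
|U(t,y)-U(t_2,y)|\le\ve^{3/2}r^2\quad\text{for }t\in[t_1,t_2].
\end{equation}
We apply Definition \ref{def} twice, first in $x$ and then in $y$, with perturbed test functions in the spirit of Evans \cite{Ev}.

Fix $y$ with $|y-y'|\le r/2$. On $(t_1,t_2)\times\{|x-x'|<r/2\}$ consider
\begin{multline*}
\phi(t,x)=U(t_2,y)+Q(x,y)-\tfrac\lambda2\theta+\ve|x-x'|^2\\
+\int_t^{t_2}\big[F_{\tau'}(X,p,s,x)+N_2\ve\big]\,ds.
\end{multline*}
By \eqref{corr} we have $|D^2\phi-X|+|D\phi-p|\le N\ve$. Hence $\partial_t\phi+F_{\tau'}[\phi]\le0$ a.e.\ for a suitable $N_2$.

For $t=t_2$ we have $u\le\phi$ by \eqref{touch2}. The same is true for $|x-x'|=r/2$ if $\ve$ is small. Indeed, there the term $\ve|x-x'|^2=\ve r^2/4$ exceeds the sum of the bound in \eqref{time}, $\lambda\theta/2$, and the absolute value of the integral, which is at most $N\theta/\ve$. Therefore $u(t_1,x')\le\phi(t_1,x')$. In other words, for all $|y-y'|\le r/2$,
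\begin{equation}\label{mid}
U(t_2,y)\ge k-Q(x',y),\qquad k:=u(t_1,x')+\tfrac\lambda2\theta-I_1-N_2\ve\theta,
\end{equation}
where $I_1=\int_{t_1}^{t_2}F_{\tau'}(X,p,s,x')\,ds$.

Next, on $(t_1,t_2)\times\{|y-y'|<r/2\}$ consider
$$
\hat\phi(t,y)=k-Q(x',y)-\ve|y-y'|^2+\int_t^{t_2}\big[F_\tau(Y,p',s,y)-N_2\ve\big]\,ds.
$$
As above, $\partial_t\hat\phi+F_\tau[\hat\phi]\ge0$ if $N_2$ is large enough. By \eqref{mid} and \eqref{time}, $\hat\phi\le U$ on the parabolic boundary. Hence $\hat\phi(t_1,y')\le U(t_1,y')$. Since \eqref{touch2} is an equality at $(t_1,x',y')$, this means that
\begin{equation}\label{last}
\tfrac\lambda2\theta\le I_1-\int_{t_1}^{t_2}F_\tau(Y,p',s,y')\,ds+2N_2\ve\theta.
\end{equation}

Averaging a bounded function of time over windows of length at most $\tau$ changes its integral over an interval by at most $\tau$ times its sup norm. So replacing $F_{\tau'}$ with $F_\tau$ changes $I_1$ by at most $N\tau/\ve$. This is at most $N\ve\theta$, because $\tau=\ve^n$, $\ve^2\theta=c^4\ve^{8(d+1)^2+6}$, and $n\ge8(d+1)^2+8$. Now \eqref{last} and \eqref{Fdiff} give $\lambda\le N\Lambda L^2\ve$. Choosing $N_1$ larger than this $N$, we reach a contradiction.\qed

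\section{Proof of Theorem \ref{paths}}\label{s6}

Let $Z$ be the sum of four independent stationary reflecting Brownian motions in $[0,1]^d$. This process is bounded and continuous. Its characteristic function $\hat\mu(\xi)=Ee^{i\xi\cdot Z_t}$ satisfies $|\hat\mu(\xi)|\le\prod_j\min(1,2/|\xi^j|)^4$. Hence
\begin{equation}\label{spline}
\int_{|\xi|\ge R}(1+|\xi|^2)|\hat\mu(\xi)|\,d\xi\le\frac N{1+R},\qquad R\ge0.
\end{equation}
Reflecting Brownian motion in a cube has a spectral gap. So, for $|h|\le1$, the covariance of $h(Z_s)$ and $h(Z_t)$ is at most $e^{-c|t-s|}$ in absolute value.

Take independent copies $Z^k$ of $Z$, $k\ge0$, and put
$$
\Xi_k=\exp\big(2^{k(d+3)}\big),\qquad m_k=\Xi_k^{3(d+4)},\qquad V_t=\sum_{k\ge0}2^{-k}Z^k_{m_kt}.
$$
Fix $\varphi\in\cC$ and let $w=\varphi+V$. The process $w^k_t=w_t-2^{-k}Z^k_{m_kt}$ is independent of $Z^k$. Define
$$
R_k(t,\xi)=\int_0^te^{i\xi\cdot w^k_s}\big[e^{i2^{-k}\xi\cdot Z^k_{m_ks}}-\hat\mu(2^{-k}\xi)\big]\,ds.
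$$
Conditioning on $w^k$ we get $E|R_k(t,\xi)|^2\le N/m_k$. The function $R_k$ is $2$-Lipschitz in $t$. Using a grid of step $m_k^{-1/3}$, we find that $R_k^*(\xi):=\sup_t|R_k(t,\xi)|$ satisfies $ER^*_k(\xi)\le Nm_k^{-1/3}$. It follows that
$$
\Sigma:=\sum_{k\ge0}\Xi_k\int_{|\xi|\le\Xi_k}(1+|\xi|^2)R_k^*(\xi)\,d\xi
$$
has expectation at most $N\sum_k\Xi_k^{-1}$. In particular, $\Sigma<\infty$ almost surely.

Let $\hat\ell_{t,\tau}(\xi)=\tau^{-1}\int_t^{t+\tau}e^{i\xi\cdot w_s}\,ds$. For every $j$,
$$
|\hat\ell_{t,\tau}(\xi)|\le|\hat\mu(2^{-j}\xi)|+2\tau^{-1}R_j^*(\xi).
$$
Let $k$ be the least index with $\Xi_k\ge1/\tau$, so that $2^{k(d+3)}\le2^{d+3}\ln(e/\tau)$. Use the above bound with $j=k$ for $|\xi|\le\Xi_k$, and with $j>k$ for $\Xi_{j-1}<|\xi|\le\Xi_j$. By \eqref{spline},
\begin{align*}
\int_{\bR^d}(1+|\xi|^2)|\hat\ell_{t,\tau}(\xi)|\,d\xi
&\le N2^{k(d+2)}+N\sum_{j>k}2^{j(d+3)}\Xi_{j-1}^{-1}+2\Sigma\\
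&\le(N+2\Sigma)[\ln(e/\tau)]^{(d+2)/(d+3)}.
\end{align*}

Let $\mathcal G$ be the set of paths for which a bound of this form holds for all $t$ and $\tau$ with some finite constant. It is a Borel set, since the left-hand side is lower semicontinuous in $w$. By Fourier inversion, every $w\in\mathcal G$ satisfies the conclusion of the theorem. We have shown that $\varphi+V\in\mathcal G$ almost surely for every $\varphi\in\cC$. It remains to take as $P$ the law of $V$ conditioned on a compact set of positive probability.\qed

\end{document}
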